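\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem{theoroman}{Theorem}
\renewcommand{\thetheoroman}{\Roman{theoroman}}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem*{maintheo}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\partn}[1]{{\smallskip\noindent\textbf{#1.}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\hV}{\widehat{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CJ}{\operatorname{Crit}'(f)}
\newcommand{\CV}{\operatorname{CV}'(f)}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
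\DeclareMathOperator{\HD}{HD}

\begin{document}

\title{Large derivatives and sharp mixing rates for rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a rational map without parabolic cycles has a super-polynomially mixing absolutely continuous invariant measure as soon as the derivatives along its critical orbits in the Julia set tend to infinity. No summability, renormalization or expansion hypothesis is needed. We also find the optimal mixing rate in terms of the growth of these derivatives.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the statistical behavior of a one-dimensional map~$f$ that satisfies the \emph{Large Derivatives} condition,
\begin{equation}\label{e:LD}
\lim_{n\to\infty}|Df^n(v)|=\infty\quad\text{for every critical value $v$ in the Julia set $J(f)$.}
\end{equation}
We look for an invariant probability measure~$\nu$ that is absolutely continuous with respect to a reference measure~$\mu$. For an interval map, $\mu$ is Lebesgue measure. For a rational map, it is a conformal measure on~$J(f)$ whose exponent is the Hausdorff dimension~$\HD(J(f))$. We then ask for the rate of decay of the correlations
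$$\sC_n(\varphi,\psi)=\int\varphi\circ f^n\cdot\psi\,d\nu-\int\varphi\,d\nu\int\psi\,d\nu,$$
where $\varphi$ is bounded and $\psi$ is H\"older continuous. The measure~$\nu$ is \emph{polynomially mixing of exponent~$\gamma$} if these are all $O(n^{-\gamma})$, and \emph{super-polynomially mixing} if this is so for every~$\gamma$.

For interval maps, \eqref{e:LD} gives the existence of~$\nu$ by work of Bruin, Rivera-Letelier, Shen and van Strien~\cite{BRSS}, and super-polynomial mixing by work of Rivera-Letelier and Shen~\cite{RS}. Less was known for rational maps. After the results of Przytycki~\cite{Prz} and of Graczyk and Smirnov~\cite{GS09}, it was shown in~\cite[Theorem~II]{RS} that there is a super-polynomially mixing~$\nu$ in two cases:
\begin{itemize}
\item $f$ satisfies~\eqref{e:LD} and is an at most finitely renormalizable polynomial with only hyperbolic periodic points;
\item $f$ has no parabolic cycles, and $\sum_n|Df^n(v)|^{-1}<\infty$ for every critical value~$v$ in~$J(f)$.
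\end{itemize}
These two cases are still the standing hypotheses of recent work such as~\cite{Ji}. We show that \eqref{e:LD} alone is enough.

\begin{theoroman}\label{t:I}
Let $f$ be a rational map of degree at least two, without parabolic cycles, that satisfies~\eqref{e:LD}. Then there is exactly one conformal measure~$\mu$ of exponent $\HD(J(f))$ on~$J(f)$, and exactly one invariant probability measure~$\nu$ that is absolutely continuous with respect to~$\mu$. The measure~$\nu$ is super-polynomially mixing.
\end{theoroman}

Our second result gives the precise rate. A \emph{gauge} is a concave, increasing and unbounded function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$. Every map satisfying~\eqref{e:LD} has $|Df^n(v)|\ge e^{\omega(n)}$ for some gauge and all large~$n$. Put
$$\Phi(n)=\sum_{k=1}^n\frac{\omega(k)}{k}.$$

\begin{theoroman}\label{t:II}
Let $\omega$ be a gauge.
\begin{enumerate}
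\item[1.] Let $f$ be a rational map as in Theorem~\ref{t:I}, or a topologically exact $C^3$ multimodal interval map with non-flat critical points and only hyperbolic repelling periodic points. Suppose that $|Df^n(v)|\ge e^{\omega(n)}$ for every critical value $v\in J(f)$ and all large~$n$. Then for each $\alpha\in(0,1]$ there is $c>0$ such that, for $\varphi$ bounded and $\psi$ H\"older of exponent~$\alpha$,
$$\sC_n(\varphi,\psi)=O\bigl(e^{-c\Phi(n)}\bigr).$$
\item[2.] There are a complex polynomial satisfying the hypotheses of part~$1$, a constant $C>0$, a bounded function~$\varphi$ and a Lipschitz function~$\psi$ such that $\sC_n(\varphi,\psi)$ is not $O(e^{-C\Phi(n)})$.
\end{enumerate}
\end{theoroman}

For example, derivatives that grow like $\log n$, $n^\beta$ and $\exp(n^\beta)$ with $\beta\le1$ give, respectively, the rates
$$n^{-c\log\log n},\qquad \exp(-c\log^2n),\qquad \exp(-cn^\beta).$$
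Since $\Phi(n)\le\omega(n)(1+\log n)$, part~$2$ also shows that Theorem~\ref{t:I} is optimal: no single super-polynomial rate holds for all the maps in that theorem.

For interval maps, Bruin, Luzzatto and van Strien~\cite{BLS} obtained the rates $\exp(-n^{\beta'})$, $\beta'<\beta$, in the third example with $\beta<1$. In the first two examples \cite{RS} gives an unspecified super-polynomial rate. Exact rates for some generalized Fibonacci interval maps were found by Gao and Shen~\cite{GaoS}. We do not prove a version of part~$2$ for interval maps.

We now describe the proofs. The Main Theorem of~\cite{RS} has two hypotheses, ``backward contraction'' and ``expansion away from critical points''. We derive the first from~\eqref{e:LD}, and the second from the first.

Backward contraction was obtained under summability in~\cite{Riv}, using Przytycki's shrinking neighborhoods~\cite{Prz}. For the polynomials above it was obtained by Li and Shen~\cite{LS10}, using the complex bounds of~\cite{KvS}. With shrinking neighborhoods, one pulls back a round disk and reduces its radius whenever a critical value is met. We remove instead a small piece near the boundary of a simply connected domain. The loss in conformal radius is then quadratic in the size of the piece, and it is bounded by a product of two terms. Each term is square summable, because it measures the area of one of a family of disjoint sets. So the total loss is controlled by the \emph{infimum} of the derivatives, and no series in the derivatives appears.

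Rivera-Letelier showed with his Connecting Lemma that a backward contracting map has no rotation domains, and no Cremer cycles if $J(f)\ne\overline\C$. He asked for a direct proof, and left open whether Cremer cycles can occur in general~\cite[\S\S1.4--1.5]{Riv}. We prove that they cannot, by adapting a covering argument of Ma\~n\'e~\cite{Man}.

For Theorem~\ref{t:II} we first decompose backward orbits, in the spirit of Graczyk and Smirnov~\cite{GS98}, to show that an excursion of length~$n$ from a critical neighborhood expands by~$e^{c\omega(n)}$. Splitting excursions recursively then improves $\omega$ to~$\Phi$. The examples have Fibonacci-like combinatorics, compare~\cite{LM}, chosen one level at a time according to the geometry of the previous level.

As a by-product, the geometric results of~\cite[Corollary~2.7, Theorems~F and~G]{RS} apply to every map in Theorem~\ref{t:I}. Its Julia set has equal box, Hausdorff and hyperbolic dimensions, is locally connected if it is connected, and is holomorphically removable if $f$ is a polynomial. Another consequence is that $\liminf_n|Df^n(v)|$ is bounded by a universal constant among quadratic polynomials with an irrationally indifferent cycle.

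\section{The Main Theorem and reduced statements}

\subsection{The Main Theorem}
Rational maps have degree at least two, and $\overline\C$ carries the metric $|dz|/(1+|z|^2)$. Let $\CJ$ be the set of critical points in~$J(f)$, let $\CV=f(\CJ)$, and let $\ell_c$ be the order of a critical point~$c$. We assume $\CJ\neq\emptyset$, since otherwise the maps in our theorems are hyperbolic and the results are classical. Let $\tB(c,\delta)$ be the component of $f^{-1}(B(f(c),\delta))$ containing~$c$, and put $\tB(\delta)=\bigcup_{c\in\CJ}\tB(c,\delta)$. A \emph{pull-back} of a set by~$f^m$, $m\ge0$, is a component of its preimage under~$f^m$.

\begin{defi}[\cite{Riv,RS}]
The map $f$ is \emph{backward contracting with constant~$r$} if, for all small $\delta>0$ and all $c\in\CJ$, each pull-back of $\tB(c,r\delta)$ at distance at most~$\delta$ from a critical value has diameter less than~$\delta$. It is \emph{backward contracting} if this holds for all $r>1$. It is \emph{expanding away from critical points} if, for each neighborhood~$V$ of~$\CJ$, it is uniformly expanding on the set of points of~$J(f)$ whose orbits avoid~$V$.
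\end{defi}

A probability measure~$\mu$ on~$J(f)$ is \emph{conformal of exponent~$t$} if $\mu(f(E))=\int_E|Df|^t\,d\mu$ whenever $f$ is injective on the Borel set~$E$. For the conical Julia set and the hyperbolic dimension, see~\cite[\S2.1]{RS}.

\begin{maintheo}
Given $\ell\ge2$, $h>0$, $\eps>0$, $\gamma>1$ and $0<p<\ell/(\ell-1)$, there is $r>1$, and for each $N\ge1$ there is $K>0$, with the following property. Let $f$ be a rational map without parabolic cycles, with $\HD(J(f))\ge h$ and $\ell_c\le\ell$ for all $c\in\CJ$. Assume one of the following:
\begin{enumerate}
\item[(a)] $f$ is backward contracting with constant~$r$;
\item[(b)] $\#\CJ\le N$, and $\liminf_n|Df^n(v)|\ge K$ for all $v\in\CV$.
\end{enumerate}
Then:
\begin{enumerate}
\item[1.] The hyperbolic dimension of~$f$ is $\HD(J(f))$. There is an ergodic conformal measure~$\mu$ of exponent and of Hausdorff dimension $\HD(J(f))$, carried by the conical Julia set, such that $\mu(B(x,\delta))\le\delta^{\HD(J(f))-\eps}$ for all $x\in J(f)$ and all small~$\delta$. Every other conformal measure on~$J(f)$ has a larger exponent and is carried by a set of dimension less than~$h$.
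\item[2.] There is a unique invariant probability measure $\nu\ll\mu$. It is polynomially mixing of exponent~$\gamma$, and its density is in~$L^p(\mu)$.
\end{enumerate}
\end{maintheo}

The Main Theorem of~\cite{RS} gives these conclusions under~(a), with the additional hypotheses that $f$ is expanding away from critical points and has no neutral cycles at all.

\subsection{Reduced statements}

\begin{theoalph}\label{t:A}
Given $N$, $\ell$ and $r>1$, there is $K>0$ such that the following holds. A rational map with at most~$N$ critical points in~$J(f)$, all of order at most~$\ell$, and with $\liminf_n|Df^n(v)|\ge K$ for all $v\in\CV$, is backward contracting with constant~$r$.
\end{theoalph}

\begin{theoalph}\label{t:B}
A rational map without parabolic cycles that is backward contracting with constant~$2^{81}$ is expanding away from critical points. It has no Cremer cycles, Siegel disks or Herman rings.
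\end{theoalph}

The next two results are the main steps towards Theorem~\ref{t:II}. An interval map is always replaced by its boundary-anchored extension from~\cite[proof of Theorem~I]{RS}, whose Julia set is its whole domain.

\begin{theoalph}\label{t:C}
Let $f$ be as in part~$1$ of Theorem~\ref{t:II}, and let $\rho>0$ be small. There are $c,C>0$ such that
$$|Df^m(x)|\ge C^{-1}e^{c\Phi(m)}$$
whenever $x\in J(f)$ and $f^m$ maps a neighborhood of~$x$ diffeomorphically onto $B(f^m(x),\rho)$.
\end{theoalph}

\begin{theoalph}\label{t:D}
For every gauge~$\omega$ there is a polynomial~$f$ satisfying the hypotheses of part~$1$ of Theorem~\ref{t:II}, with $\CJ=\{0\}$ and with the following property. There are $C>0$, integers $T_k\to\infty$ and radii $s_k\to0$ such that $s_k\ge e^{-C\Phi(T_k)}$ and the sets $f^{T_k}(\{|z|<s_k\})$ converge to a point.
\end{theoalph}

Theorems~\ref{t:A}, \ref{t:B}, \ref{t:C} and~\ref{t:D} are proved in \S\S\ref{s:A}, \ref{s:B}, \ref{s:C} and~\ref{s:D}. Theorem~\ref{t:II} is deduced from them in~\S\ref{s:mixing}.

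\subsection{Proof of the Main Theorem}
Let $r\ge2^{81}$ be at least the constant given by the Main Theorem of~\cite{RS}, and let $K$ be given by Theorem~\ref{t:A}. Then (b) implies~(a). By Theorem~\ref{t:B}, a map satisfying~(a) has no neutral cycles and is expanding away from critical points, so the Main Theorem of~\cite{RS} applies to it. \qed

Theorem~\ref{t:I} follows, since $\HD(J(f))>0$ and \eqref{e:LD} gives~(b) for every~$K$.

\section{Preliminaries}

\subsection{Notation}
We write $\D(z,\rho)$ for a Euclidean disk, $\D_\rho=\D(0,\rho)$ and $\D=\D_1$. If $W$ is a pull-back of a ball or of some $\tB(c,\delta)$ by~$f^m$, then $W_k$, for $0\le k\le m$, denotes the pull-back by~$f^k$ that contains $f^{m-k}(W)$. If none of $W_1,\dots,W_m$ contains a critical point, then $f^m$ maps $W$ diffeomorphically onto~$W_0$, and we call $W$ \emph{diffeomorphic}.

By Sullivan's theorem and the classification of Fatou components, the orbit of a compact subset of the Fatou set of a rational map can accumulate on~$J(f)$ only at parabolic periodic points.

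\subsection{Univalent maps}
The Koebe principle holds for inverse branches~$g$ of iterates of~$f$ on small balls $B(x,s)$, with constants depending only on~$f$; see~\cite[\S2.3]{Riv} and~\cite[Lemma~3.1]{RS}. Thus $g$ has bounded distortion on $B(x,\theta s)$ for each fixed $\theta<1$. In particular, $g(B(x,s/2))$ has diameter at most $Cs|Dg(x)|$ and contains $B(g(x),s|Dg(x)|/C)$.

The next lemma is a form of the distance estimate of Gehring and Osgood~\cite{GO}.

\begin{lemm}\label{l:two point}
Let $g:\D\to\C$ be univalent, let $\zeta\in\D$, and put $\eps=1-|\zeta|$. If the arc $g([0,\zeta])$ has length at least $t>0$, then
$$\eps^2t^2\le32\min\{t,|g'(0)|\}\cdot\eps|g'(\zeta)|.$$
\end{lemm}
\begin{proof}
Let $r_0$ and $r_1$ be the distances from $g(0)$ and $g(\zeta)$ to $\partial g(\D)$. By the Schwarz lemma, $r_0\le|g'(0)|$ and $r_1\le2\eps|g'(\zeta)|$. By Koebe's one-quarter theorem, the hyperbolic metric of $g(\D)$, of curvature~$-1$, has density at least $1/(2\dist(\cdot,\partial g(\D)))$. The arc has hyperbolic length at most $\log(2/\eps)$. Integrating over its initial and final parts of length~$t/2$ gives
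$$\log\frac2\eps\ge\frac12\log\Bigl(1+\frac t{2r_0}\Bigr)+\frac12\log\Bigl(1+\frac t{2r_1}\Bigr).$$
Hence $\eps^2t^2\le16\min\{t,r_0\}\,r_1$.
\end{proof}

\begin{lemm}\label{l:cut}
Let $\zeta\in\D$ and $\eps=1-|\zeta|\le1/4$. There is a simply connected domain $X\subset\D\setminus\D(\zeta,\eps)$ containing~$0$ whose conformal radius at~$0$ is at least $1-8\eps^2$.
\end{lemm}
\begin{proof}
We may assume $\zeta>0$. The map $u=(1-z)/(1+z)$ sends $\D$ onto the right half-plane, $0$ to~$1$, and $\D(\zeta,\eps)$ into $\{|u|<2\eps\}$. Let $X=\{z\in\D:|u|>2\eps\}$. Then $u-4\eps^2/u$ maps $X$ conformally onto the right half-plane, so the conformal radius of~$X$ is $(1-4\eps^2)/(1+4\eps^2)$.
\end{proof}

\subsection{Backward contracting maps}
A map as in part~$1$ of Theorem~\ref{t:II} is backward contracting and expanding away from critical points. This follows from Theorems~\ref{t:A} and~\ref{t:B} in the complex case, and from~\cite[proof of Theorem~I]{RS} in the real case. So the following results are available in \S\S\ref{s:C} and~\ref{s:mixing}.

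\begin{fact}[{\cite[Theorem~A and Lemma~3.12]{RS}}]\label{f:shrinking}
There are $\rho_0,\kappa,C>0$ such that:
\begin{enumerate}
\item[1.] the diameters of the pull-backs of $B(y,\rho_0)$ by~$f^m$ tend to~$0$ as $m\to\infty$, uniformly in $y\in J(f)$;
\item[2.] each pull-back of a set~$Q$ meeting~$J(f)$ has diameter at most $C\diam(Q)^\kappa$.
\end{enumerate}
\end{fact}

\begin{fact}[{\cite[Theorem~C, Remark~2.15 and \S6.4]{RS}}]\label{f:inducing}
There are neighborhoods $V\Subset\hV$ of~$\CJ$, with one component for each point of~$\CJ$, and an induced map $F=f^{m(\cdot)}:D\to V$ with $D\subset V$ and $\mu(V\setminus D)=0$, such that:
\begin{enumerate}
\item[1.] each inverse branch of an iterate of~$F$ is defined on a component of~$V$ and extends diffeomorphically to the corresponding component of~$\hV$;
\item[2.] $\sum_W\diam(W)^t<\infty$ for some $t<\HD(J(f))$, where $W$ runs over the components of~$D$;
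\item[3.] the first return map $G=f^R$ of~$F$ to some component~$Y$ of~$V$ is an aperiodic inducing scheme in the sense of Young~\cite{You}, and $\nu$ is the invariant measure it generates.
\end{enumerate}
\end{fact}

We spell out part~$3$ in~\S\ref{s:mixing}. Finally, $\omega(k)/k$ is nonincreasing. So $\omega$ and $\Phi$ are subadditive, $\Phi(n)\le\omega(1)n$, and
\begin{equation}\label{e:Phi}
\Phi(m+n)\le\Phi(m)+\omega(n)\quad\text{for }n\le m.
\end{equation}
Moreover $\Phi(n)/\log n\to\infty$, because $\omega$ is unbounded.

\section{Large derivatives and backward contraction}\label{s:A}
In this section we prove Theorem~\ref{t:A}. Let $f$ satisfy its hypotheses, with $K$ to be chosen.

\subsection{Normalization}
The Fatou set and the repelling periodic points together form a dense set. Choose a point of this set whose distance to $\CJ\cup\CV$ is bounded below in terms of~$N$, and rotate it to~$\infty$. Near $\CJ\cup\CV$, the Euclidean metric is then between $1$ and $\lambda$ times the spherical one, where $\lambda$ depends only on~$N$. \emph{In this section distances, derivatives and the sets $\tB(c,\delta)$ are Euclidean.}

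No point of~$\CV$ has a critical point in its orbit. So there is a neighborhood~$U$ of~$\CJ$ such that
\begin{equation}\label{e:U}
|(f^{j+1})'(v)|\ge K/(2\lambda)\quad\text{whenever $v\in\CV$, $j\ge0$ and $f^j(v)\in U$.}
\end{equation}
We take $U$ so small that it avoids the orbit of~$\infty$, and the orbit of a neighborhood of each critical value in the Fatou set. In particular, all pull-backs of subsets of~$U$ lie in~$\C$.

\subsection{Univalent pull-backs}

\begin{prop}\label{p:univalent}
Let $c\in\CJ$, $D=\D(c,\rho)\subset U$, $\delta>0$ and $0<\eta\le1/100$. Assume that
$$|(f^j)'(v)|\ge\Lambda:=2^{14}\sqrt N\,\frac{\rho}{\eta\delta}\quad\text{whenever $v\in\CV$ and $f^j(v)\in D$.}$$
Let $z_0=c,z_1,\dots,z_n$ satisfy $f(z_{j+1})=z_j$, and suppose that $z_1,\dots,z_n$ lie outside $\tB(\delta)\cup\D(c,2\eta\rho)$. Then $f^n$ has a univalent inverse branch on $\D(c,\rho/8)$ sending $c$ to~$z_n$.
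\end{prop}

\begin{proof}
We construct simply connected domains $D=\Omega_0\supset\Omega_1\supset\dots\supset\Omega_n\ni c$, and inverse branches $G_j$ of~$f^j$ on~$\Omega_j$ with $G_j(c)=z_j$. Each $\Omega_{j+1}$ is obtained from~$\Omega_j$ by finitely many \emph{cuts}. We show by induction that every domain in the construction has conformal radius at least~$\rho/2$ at~$c$, and hence contains $\D(c,\rho/8)$.

\partn{1} \emph{Cuts.}
Suppose that $G_j$ is defined for some $j<n$, and that $\Omega\subset\Omega_j$ is the current domain. Let $\varphi:\D\to\Omega$ be conformal with $\varphi(0)=c$, and put $g=G_j\circ\varphi$. The point $z_{j+1}$ is in $J(f)\setminus\tB(\delta)$, so it is not critical. If the germ of $f^{-1}\circ g$ sending $0$ to~$z_{j+1}$ can be continued along every radius, then it extends to~$\D$. In this case we put $\Omega_{j+1}=\Omega$, and obtain~$G_{j+1}$.

Otherwise there is $\zeta\in\D$ such that the arc $g([0,\zeta])$ lifts by~$f$ to an arc from $z_{j+1}$ to a critical point~$c'$. Put $v=f(c')=g(\zeta)$. Since $f^j(v)=\varphi(\zeta)\in U$, we have $v\in\CV$. Define
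$$\eps=1-|\zeta|,\quad d=\eps|\varphi'(\zeta)|,\quad t=\max\{\delta,|z_j-v|\},\quad s=\min\{t,\rho|G_j'(c)|\}.$$
The arc $g([0,\zeta])$ leaves $\D(v,\delta)$, because $z_{j+1}\notin\tB(c',\delta)$. So its length is at least~$t$. Moreover $|g'(0)|\le\rho|G_j'(c)|$ and $\eps|g'(\zeta)|=d/|(f^j)'(v)|\le d/\Lambda$. Lemma~\ref{l:two point} gives
\begin{equation}\label{e:loss}
\eps^2\le\frac{32}{\Lambda}\cdot\frac{s}{t^2}\cdot d.
\end{equation}
We shall see that $\eps\le1/4$. The cut consists in replacing $\Omega$ by~$\varphi(X)$, where $X$ is given by Lemma~\ref{l:cut}. It removes the point~$f^j(v)$, so each pair $(j,v)$ causes at most one cut.

Index by~$k$ the cuts made so far together with the one about to be made, and attach this index to the objects above. It suffices to prove that
\begin{equation}\label{e:total loss}
\sum_k\eps_k^2\le1/16.
\end{equation}
Indeed, the new cut can then be made, and after it the conformal radius is at least $\rho\prod_k(1-8\eps_k^2)\ge\rho/2$.

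\partn{2} \emph{The first area estimate.}
The set $\varphi_k(\D(\zeta_k,\eps_k))$ lies in the domain before the $k$-th cut, and is removed by that cut. So these sets are pairwise disjoint subsets of~$D$. The $k$-th one has area at least $\pi d_k^2$, since $|\varphi_k'|^2$ is subharmonic. Thus
\begin{equation}\label{e:area1}
\sum_kd_k^2\le\rho^2.
\end{equation}

\partn{3} \emph{The second area estimate.}
Put $D'=\D(c,\eta\rho)$. For $1\le i\le j$, the map $G_i$ is univalent on $\D(c,\rho/8)$. It omits the critical point~$c$, since $f^i\circ G_i$ is the identity. By the Koebe theorems, $\rho|G_i'(c)|\le32|z_i-c|$, and for $z\in D'$,
$$|G_i(z)-z_i|\le\frac{32\eta}{(1-8\eta)^2}|z_i-c|<\frac12|z_i-c|.$$
As $|z_i-c|\ge2\eta\rho$, it follows that $G_i(D')\cap D'=\emptyset$. Since $f^i\circ G_{i'}=G_{i'-i}$ for $i<i'$, the sets $G_0(D'),\dots,G_j(D')$ are pairwise disjoint.

Fix $v\in\CV$ and consider the indices~$k$ with $v_k=v$. The corresponding times~$j_k$ are distinct, so the disks $\D(z_{j_k},\eta s_k/4)\subset G_{j_k}(D')$ are pairwise disjoint. On the $k$-th disk, $\max\{\delta,|z-v|\}\le2t_k$. Therefore
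$$\sum_{k:\,v_k=v}\frac{\pi(\eta s_k/4)^2}{(2t_k)^4}\le\int_\C\frac{dx\,dy}{\max\{\delta,|z-v|\}^4}=\frac{2\pi}{\delta^2}.$$
Summing over~$v$, we obtain
\begin{equation}\label{e:area2}
\sum_k\frac{s_k^2}{t_k^4}\le\frac{512N}{\eta^2\delta^2}.
\end{equation}

\partn{4}
By \eqref{e:loss}, \eqref{e:area1}, \eqref{e:area2} and the Cauchy--Schwarz inequality,
$$\sum_k\eps_k^2\le\frac{32}\Lambda\cdot\frac{\sqrt{512N}}{\eta\delta}\cdot\rho=\frac{32\sqrt{512}}{2^{14}}<\frac1{16}.$$
This proves~\eqref{e:total loss}, and the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{t:A}}
We may assume $r\ge\max\{2,\lambda\}$. Put
$$R=1000r^2,\qquad\eta=1/(4R),\qquad K=2^{18}\lambda\ell\sqrt N\,R^{\ell+1}.$$
We prove the following for all small~$\delta$:
\begin{quote}
$(*)$ if $c\in\CJ$, and $W$ is a pull-back of $\tB(c,r\delta)$ by~$f^m$ with $\dist(W,\CV)\le\delta$, then $\diam(W)<\delta/r$.
\end{quote}
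By the choice of~$U$, such pull-backs stay away from the other critical values. So $(*)$, applied with $\lambda\delta$ in place of~$\delta$, gives backward contraction with constant~$r$ in the spherical metric.

Write $f(z)-f(c)\sim A_c(z-c)^{\ell_c}$ near~$c$, and put $\rho=R(\delta/|A_c|)^{1/\ell_c}$. For small~$\delta$ we have
$$\D(c,2\eta\rho)\subset\tB(c,\delta),\qquad\tB(c,r\delta)\subset\D(c,r\rho/R),$$
and $|f'|\le2\ell R^\ell\delta/\rho$ on $\D(c,\rho)\subset U$. By~\eqref{e:U} and the choice of~$K$, the derivative hypothesis of Proposition~\ref{p:univalent} holds.

We prove $(*)$ by induction on~$m$. Take a backward orbit $z_0=c,\dots,z_m\in W$, and let $n\le m$ be maximal such that $z_1,\dots,z_n\notin\tB(\delta)$. Then $\dist(W_n,v)\le\delta$ for some $v\in\CV$. Let $G$ be the inverse branch of~$f^n$ given by the proposition, so that $W_n=G(\tB(c,r\delta))$.

If $v\in G(\D(c,\rho/16))$, the Koebe distortion theorem gives $\rho|G'(c)|\le7\rho/\Lambda\le\delta$. If not, the one-quarter theorem gives $\rho|G'(c)|\le64|z_n-v|$. In both cases,
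$$\diam(W_n)\le\frac{4r}R\,\rho|G'(c)|\le\frac{256r}R\bigl(\delta+\diam(W_n)\bigr),$$
and so $\diam(W_n)<\delta/r$. If $n=m$ we are done. Otherwise $z_{n+1}\in\tB(c',\delta)$ for some $c'\in\CJ$, and hence $W_{n+1}\subset\tB(c',2\delta)$. Thus $W$ lies in a pull-back of $\tB(c',r\delta)$ by $f^{m-n-1}$, and the induction hypothesis applies. \qed

\section{Expansion away from critical points}\label{s:B}
In this section $f$ is as in Theorem~\ref{t:B}, and $r=2^{81}$. As there are no parabolic cycles, each orbit in the Fatou set stays at a positive distance from~$J(f)$.

\begin{lemm}\label{l:small}
For each $\delta>0$ there is $s_0>0$ such that $\diam g(B(x,s/2))<\delta$ whenever $\dist(x,J(f))<s_0$, $s<s_0$, and $g$ is an inverse branch of an iterate of~$f$ on $B(x,s)$.
\end{lemm}
\begin{proof}
Otherwise, by the Koebe principle and compactness, there are a disk~$B$ and integers $n_k\to\infty$ such that $f^{n_k}(B)$ converges to a point of~$J(f)$. If $B$ met~$J(f)$, then $f^n(B)$ would contain~$J(f)$ for all large~$n$. So $B$ lies in the Fatou set, which is also impossible.
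\end{proof}

\begin{prop}\label{p:stable}
For each small $\delta>0$ there is $\rho>0$ such that the following holds. If $x\in J(f)$, $v\in\CV$, and a pull-back of $B(x,\rho)$ meets $B(v,\delta)$, then it is contained in $B(v,r\delta)$.
\end{prop}
\begin{proof}
Let $s_0$ be given by Lemma~\ref{l:small}. We take it small, and in particular less than the distance from~$J(f)$ to the critical orbits in the Fatou set. Call $B(x,s)$ \emph{admissible} if $\dist(x,J(f))+2s<s_0$. We prove the assertion for all admissible disks. Suppose that it fails for a pull-back~$W$ of an admissible disk $B(x,s)$ by~$f^n$ and for $v\in\CV$, and choose such an example with $n$ minimal.

Let $W'$ be a non-diffeomorphic pull-back by~$f^n$ of any admissible disk. Some $W'_k$ with $1\le k\le n$ contains a point $c\in\CJ$. By the minimality of~$n$, we have $W'_{k-1}\subset B(f(c),r\delta)$. Hence $W'$ lies in a pull-back of $\tB(c,r\delta)$. By backward contraction, $X=W'$ satisfies
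\begin{equation}\label{e:short}
\text{$\diam(X)<t$ whenever $t\in[\delta,r\delta]$ and $\dist(X,v)\le t$.}
\end{equation}
Since $W$ does not satisfy~\eqref{e:short}, it is diffeomorphic. Let $g:B(x,s)\to W$ be the inverse of~$f^n$.

Let $\{x_i\}$ be a maximal $s/4$-separated subset of $B(x,s)$. Comparing areas, we see that it has at most~$81$ points. The sets $X_i=g(B(x,s)\cap B(x_i,s/4))$ are connected and cover~$W$. The disk $B(x_i,s/2)$ is admissible; consider its pull-back by~$f^n$ containing~$X_i$. If this pull-back is diffeomorphic, then $\diam(X_i)<\delta$ by Lemma~\ref{l:small}. If not, it satisfies~\eqref{e:short}. In both cases $X_i$ satisfies~\eqref{e:short}, so it meets at most one of the $82$ circles $\partial B(v,2^k\delta)$, $0\le k\le81$. But the connected set~$W$ meets all of them, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:B}]
\partn{1}
Given a neighborhood~$V$ of~$\CJ$, choose $\delta$ with $\tB(r\delta)\subset V$, and let $\rho<\diam(J(f))/2$ be small enough for Proposition~\ref{p:stable}. Let $x\in J(f)$ be such that $x,\dots,f^{n-1}(x)\notin V$, and let $W\ni x$ be the pull-back of $B(f^n(x),\rho)$ by~$f^n$. If $W_k$ contained a critical point for some $k\ge1$, the proposition would give $W_k\subset V$, which is false. So $W$ is diffeomorphic, and it contains $B(x,\rho/(C|Df^n(x)|))$.

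For $n$ large, independently of~$x$, we have $f^n(B(x,\rho/(2C)))\supset J(f)$. For such~$n$ it follows that $|Df^n(x)|\ge2$. Thus $f$ is expanding away from critical points. In particular, it has no Cremer cycles.

\partn{2}
Suppose that $O$ is the union of a cycle of Siegel disks or Herman rings. If $\partial O$ contains no critical point, then by part~$1$ there is $n$ with $|Df^n|>1$ on a neighborhood of~$\partial O$. This neighborhood contains a finite union of analytic Jordan curves that $f^n$ maps bijectively onto itself. Comparing lengths gives a contradiction.

So let $c\in\partial O$ be critical. For small~$\delta$, take an arc $\Gamma\subset O\cap\tB(c,4\delta)$ from $\tB(c,\delta)$ to $\partial\tB(c,3\delta)$. There are $n_k\to\infty$ such that $(f|_O)^{-n_k}$ tends to the identity on~$\Gamma$. For large~$k$, the arc $(f|_O)^{1-n_k}(\Gamma)$ meets $B(f(c),\delta)$ and has diameter greater than~$\delta$. It lies in a pull-back of $\tB(c,4\delta)$, contrary to backward contraction.
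\end{proof}

\section{Derivatives along diffeomorphic pull-backs}\label{s:C}
In this section we prove Theorem~\ref{t:C}. Put $\ell=\max_{c\in\CJ}\ell_c$. No point of~$\CV$ has a critical point in its orbit. So there is a constant~$C$ with $|Df^m(v)|\ge e^{\omega(m+1)}/C$ for all $v\in\CV$ and $m\ge0$. Also, given~$m_0$, the first $m_0$ points of these orbits avoid $\tB(\delta)$ if $\delta$ is small.

\subsection{Pull-backs near critical values}
Let $A\ge1$ be a constant to be chosen. For $y\in J(f)$ put
$$D(y,\delta)=\tB(y,\delta)\ \text{ if }y\in\CJ,\qquad D(y,\delta)=B(y,\delta/A)\ \text{ otherwise.}$$
We only use small~$\delta$, so that the critical points met by pull-backs of these sets lie in~$J(f)$. By the Koebe principle there is $C_0\ge1$, independent of~$A$, with the following property. Let $\delta\le\Delta$, and suppose that a pull-back of $D(y,\delta)$ contains $B(x,s)$. If the corresponding pull-back~$W$ of $D(y,\Delta)$ is diffeomorphic, then
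\begin{equation}\label{e:enlarge}
W\supset B\bigl(x,s(\Delta/\delta)^{1/\ell}/C_0\bigr).
\end{equation}

Put $\eps=C_0^{-\ell}/4$. We choose $\delta_*<1$ small, and then $A$ large, so that each pull-back~$W$ of $D(y,\delta)$ by~$f^m$ that contains a point $v\in\CV$ has the following two properties.
\begin{enumerate}
\item[(a)] If $\delta_*/2\le\delta\le\delta_*$, then $\diam(W)<\eps\delta/2$.
\item[(b)] If $\delta<\delta_*/2$ and the corresponding pull-back of $D(y,2\delta)$ is diffeomorphic, then $\diam(W)<\eps\delta e^{-\omega(m+1)/2}$.
\end{enumerate}
For critical~$y$, property (a) is backward contraction. Property (b) holds because the Koebe principle gives $\diam(W)\le C\delta/|Df^{m+1}(v)|$, and $m$ is large when $\delta_*$ is small. For noncritical~$y$, property (a) follows from part~$2$ of Fact~\ref{f:shrinking}, and (b) from $\diam(W)\le C\delta/(A|Df^m(v)|)$.

By part~$1$ of Fact~\ref{f:shrinking}, there is $L\ge1$ such that
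\begin{enumerate}
\item[(c)] each pull-back of $D(y,\delta_*)$ by~$f^L$ lies in $D(y',\eps\delta_*)$ for some $y'\in J(f)$.
\end{enumerate}
Finally, choose $a\in(0,1/2]$ with $e^{a\omega(L)}\le2$.

\begin{lemm}\label{l:critical}
If $\delta\le\delta_*$, and a pull-back~$W$ of $D(y,\delta)$ by~$f^m$ meets~$\CV$, then $\diam(W)<\eps\delta e^{-a\omega(m+1)}$.
\end{lemm}
\begin{proof}
We use induction on~$m$. Let $\delta\ge\delta_*/2$. If $m<L$, use~(a). If $m\ge L$, then (c) and the induction hypothesis give
$$\diam(W)<\eps^2\delta_*e^{-a\omega(m+1-L)}\le4\eps^2\delta e^{-a\omega(m+1)},$$
and $4\eps\le1$.

Now let $\delta<\delta_*/2$. By~(b), we may assume that the pull-back $W'\supset W$ of $D(y,2\delta)$ is not diffeomorphic. So $W_k'$ contains some $c\in\CJ$, with $1\le k\le m$. The induction hypothesis applied to~$W'_{k-1}$ gives $W'_k\subset D(c,2\eps\delta e^{-a\omega(k)})$. Applying it once more, to the pull-back of this set by $f^{m-k}$, we get
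\[\diam(W)<2\eps^2\delta e^{-a\omega(k)-a\omega(m-k+1)}\le\eps\delta e^{-a\omega(m+1)}.\qedhere\]
\end{proof}

\begin{lemm}\label{l:near}
Put $C_1=1/(\eps\delta_*)$. Let $u,d\in(0,1]$ and $\dist(x,\CV)\le d$. If $B(x,ud)$ lies in a pull-back of $D(y,\delta)$ by~$f^m$, with $\delta\le\delta_*$, then
$$u^\ell d\le C_1\delta e^{-a\omega(m+1)}.$$
\end{lemm}
\begin{proof}
We again use induction on~$m$. Let $W^\Delta\ni x$ be the pull-back of $D(y,\Delta)$ by~$f^m$. Call $\Delta$ \emph{free} if $W^\Delta$ is diffeomorphic and avoids~$\CV$. Let $\Delta$ be the first of $\delta,2\delta,4\delta,\dots$ such that $\Delta\ge\delta_*/2$ or $2\Delta$ is not free. Then $\Delta\le\delta_*$, and either $\Delta=\delta$ or $\Delta$ is free.

Put $u'=u(\Delta/\delta)^{1/\ell}/C_0$. By~\eqref{e:enlarge}, in both cases $B(x,u'd)\subset W^\Delta$ and $u'\le1$. Since $4\eps=C_0^{-\ell}$, it suffices to show that
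\begin{equation}\label{e:goal}
(u')^\ell d\le4\eps C_1\Delta e^{-a\omega(m+1)}.
\end{equation}
Suppose that $\Delta\ge\delta_*/2$. If $m<L$, the right-hand side is at least~$1$. If $m\ge L$, then (c) and the induction hypothesis bound the left-hand side by $C_1\eps\delta_*e^{-a\omega(m+1-L)}$, which gives~\eqref{e:goal}.

Suppose that $\Delta<\delta_*/2$, so that $2\Delta$ is not free. If $W^{2\Delta}$ meets~$\CV$, then $(u')^\ell d\le\diam(W^{2\Delta})$, and Lemma~\ref{l:critical} gives~\eqref{e:goal}. Otherwise $W^{2\Delta}$ is not diffeomorphic. By Lemma~\ref{l:critical}, it lies in a pull-back of $D(c,2\eps\Delta e^{-a\omega(k)})$ by $f^{m-k}$, for some $c\in\CJ$ and $1\le k\le m$. The induction hypothesis then gives~\eqref{e:goal}.
\end{proof}

\subsection{Excursions}
Fix a small $\delta_1\le\delta_*/4$, and put $V_1=\tB(\delta_1)$. Define the \emph{depth} of a point by $t(x)=-\log\dist(f(x),f(c))$ if $x\in\tB(c,\delta_1)$, and $t(x)=0$ if $x\notin V_1$. For $x\in J(f)$, write $t_j=t(f^j(x))$. The orbit segment $x,\dots,f^m(x)$, $m\ge1$, is an \emph{excursion} if $t_0,t_m\in(0,\infty)$ and $t_j\le\min\{t_0,t_m\}$ for $0<j<m$. Its \emph{gain} is $\Lambda=\log|Df^m(f(x))|$. Gains add under concatenation.

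\begin{lemm}\label{l:excursion}
If $\delta_1$ is small enough, there are $b,C_2>0$ such that every excursion satisfies
\begin{align}
\Lambda+\max\{t_m-t_0,0\}&\ge b\,\omega(m),\label{e:gain1}\\
\Lambda+t_m&\ge b\,\Phi(m)-C_2.\label{e:gain2}
\end{align}
\end{lemm}
\begin{proof}
\partn{1}
Put $\delta=\exp(-\min\{t_0,t_m\})$, and let $c$ be the critical point near $f^m(x)$. Let $W\ni f(x)$ be the pull-back of $\tB(c,4\delta)$ by $f^{m-1}$. If $W_k$ contained a critical point for some $k\ge1$, Lemma~\ref{l:critical} would give $W_k\subset\tB(\delta)$, contrary to the definition of an excursion. So $W$ is diffeomorphic.

By the Koebe principle, $W\supset B(f(x),s)$, where $s=\delta^{1/\ell_c}/(C|Df^{m-1}(f(x))|)$. Since $|Df(f^m(x))|\ge e^{-(1-1/\ell_c)t_m}/C$, we have
$$s/\delta\ge C^{-2}\exp\bigl(-\Lambda-\max\{t_m-t_0,0\}\bigr).$$
Lemma~\ref{l:near} with $d=\delta$ gives $\min\{1,s/\delta\}^\ell\le4C_1e^{-a\omega(m)}$. The constants here do not depend on~$\delta_1$, and $m$ is large when $\delta_1$ is small. This proves~\eqref{e:gain1} for every $b\le a/(2\ell)$.

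\partn{2}
By expansion away from critical points and compactness, there is $b\in(0,a/(2\ell)]$ such that
\begin{equation}\label{e:outside}
\log|Df^n(z)|\ge b\,\Phi(n)-C\quad\text{if $z\in J(f)$ and $z,\dots,f^{n-1}(z)\notin V_1$.}
\end{equation}
Also $\log|Df|\ge-t-C$ on~$V_1$. So there is $C_2$ such that \eqref{e:gain2} holds for the excursions with no intermediate point in~$V_1$.

For the others we use induction on~$m$. Split the excursion at an intermediate time~$k$ of maximal depth. We get two excursions, with gains $\Lambda_1$ and~$\Lambda_2$, and $t_k\le\min\{t_0,t_m\}$. If $k\ge m-k$, we add
$$\Lambda_1+t_k\ge b\,\Phi(k)-C_2\quad\text{and}\quad\Lambda_2+t_m-t_k\ge b\,\omega(m-k).$$
If $k<m-k$, we add
$$\Lambda_1\ge b\,\omega(k)\quad\text{and}\quad\Lambda_2+t_m\ge b\,\Phi(m-k)-C_2.$$
In both cases \eqref{e:gain2} follows from~\eqref{e:Phi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:C}]
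Let $x$ and $m$ be as in the theorem. Put $T=\max_{0\le j<m}t_j<\infty$, and let $j_*<m$ be a time of depth~$T$. By~\eqref{e:outside}, we may assume $T>0$.

Let $i\le i'$ be the first and last times in $[0,m-1]$ of positive depth. Cut $[i,j_*]$ at the successive records of the depth, ties included, starting from~$i$. Cut $[j_*,i']$ in the same way, starting from~$i'$. This divides $[i,i']$ into excursions, whose end depths first increase and then decrease. Apply \eqref{e:gain2} to the longest one and \eqref{e:gain1} to the others. By~\eqref{e:Phi}, the total gain is at least $b\,\Phi(i'-i)-2T-C_2$. We use \eqref{e:outside} before time~$i$ and after time~$i'$, and $\log|Df|\ge-T-C$ at time~$i$. This gives
\begin{equation}\label{e:shallow}
\log|Df^m(x)|\ge b\,\Phi(m)-3T-C.
\end{equation}

On the other hand, the pull-back of $B(f^m(x),\rho)$ by $f^{m-j_*}$ containing $f^{j_*}(x)$ is diffeomorphic. So it omits a critical point at distance at most $Ce^{-T/\ell}$ from $f^{j_*}(x)$. By the Koebe principle, the corresponding pull-back of $B(f^m(x),\rho/2)$ has diameter at most $Ce^{-T/\ell}$. Part~$2$ of Fact~\ref{f:shrinking} and the Koebe principle then give
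$$\log|Df^m(x)|\ge\kappa T/\ell-C.$$
Together with~\eqref{e:shallow}, this proves the theorem with $c=b/(1+3\ell/\kappa)$.
\end{proof}

\section{Slowly expanding polynomials}\label{s:D}
In this section we prove Theorem~\ref{t:D}. Derivatives are Euclidean, and the constants implicit in $\asymp$ and $O(\cdot)$ are universal. Let $\Pi=\D(1,1/2)$, and let $\Pi'$ be the closure of $\D(1,1/100)$. For a large $A>0$ and for $\lambda\in\Pi$, put
$$P_\lambda(w)=(1-w)(\lambda-Aw),\qquad f_\lambda(z)=P_\lambda(z^4).$$
We have $(P_\lambda')^2=(A-\lambda)^2+4AP_\lambda$. So $P_\lambda$ has two univalent inverse branches on~$\D_4$, with values near $0$ and near~$1$, and
\begin{equation}\label{e:f'}
|f_\lambda'(z)|\asymp A|z|^3\quad\text{if }|f_\lambda(z)|<4.
\end{equation}
All points outside~$\D_2$ escape to infinity, and so do the nonzero critical points. Hence, if the orbit of $v=f_\lambda(0)=\lambda$ is bounded and $|(f_\lambda^n)'(v)|\to\infty$, then $0$ is the only critical point in the Julia set, and there are no parabolic cycles.

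\subsection{Renormalization}
Assume for now that $\omega(t)/t\to0$. Put $\omega_M=\omega+M$, where $M$ is a large universal constant.

A \emph{level} consists of integers $T,S\ge1$, numbers $\lambda\in\Pi$ and $\sigma\neq0$, and univalent maps $E,H:\D_4\to\C$. Here $\lambda$, $\sigma$, $E$ and~$H$ depend holomorphically on a parameter $\tau\in\Pi$. Writing $f=f_\lambda$ and $P=P_\lambda$, we require
\begin{equation}\label{e:level}
\begin{aligned}
f^{T-1}\bigl(P(\sigma^4E(z))\bigr)&=\sigma z,&\qquad E(\tau)&=0,\\
f^S(\sigma H(z))&=\sigma z,& H(0)&=1.
\end{aligned}
\end{equation}
In particular $f^T(0)=\sigma\tau$. We also require that the harmonic functions $a=-\log|E'(0)|$ and $b=-\log|H'(0)|$ of~$\tau$ satisfy
\begin{equation}\label{e:geometry}
5\omega_M(T)\le a\le Q\,\omega_M(T),\qquad\omega_M(S)\le b\le\tfrac12Q\,\omega_M(S)
\end{equation}
on~$\Pi$, where $Q\ge14$ is a fixed constant.

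For the initial level, take $T=S=1$, $\lambda=\tau$ and $\sigma=1$. Let $E$ be the inverse branch of~$P$ with values near~$0$, and $H$ the principal fourth root of the other one. We choose $A$ so large that the lower bounds in~\eqref{e:geometry} hold, and then $Q$ so large that the upper bounds hold.

Given a level, we construct the next one. By the Koebe theorems, $|E'|\asymp e^{-a}$ and $|H'|\asymp e^{-b}$ on~$\D_2$, and $|E(0)|\asymp e^{-a}$. Let $p$ be a holomorphic fourth root of~$E(0)$ on~$\Pi$. For $M$ large we have $H(\D_2)\subset\Pi'$ and $|p|<1/10$.

Let $q\ge1$ be an integer. For $\hat\tau\in\Pi$, the map $\tau\mapsto H_\tau^q(p(\tau)\hat\tau)$ sends $\Pi$ into~$\Pi'$. So it has a unique fixed point $\tau=\vartheta(\hat\tau)\in\Pi'$, which is holomorphic in~$\hat\tau$. Evaluating the old level at this~$\tau$, put
$$\widehat T=T+qS,\qquad\widehat S=T,\qquad\hat\lambda=\lambda,\qquad\hat\sigma=p\sigma,$$
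$$\widehat E(z)=p^{-4}E(H^q(pz)),\qquad\widehat H(z)=p^{-1}E(pz)^{1/4}.$$
The root is chosen so that $\widehat H(0)=1$; it exists on~$\D_4$ because $\tau\notin p\D_4$. These data satisfy~\eqref{e:level} with parameter~$\hat\tau$, and
$$\hat a=a/4+q(b+O(1)),\qquad\hat b=a/4+O(1).$$
In particular $\hat b$ satisfies~\eqref{e:geometry}.

Put $e_q=a(1)/4+qb(1)$. By Harnack's inequality, on~$\Pi'$ the functions $a$ and~$b$ are within a factor $51/49$ of their values at~$1$. Hence $0.9e_q\le\hat a\le1.1e_q$. We let $q\ge1$ be minimal such that
$$e_q\ge6\,\omega_M(T+qS);$$
it exists because $\omega(t)/t\to0$. Then $\hat a\ge5\omega_M(\widehat T)$. If $q=1$, then $e_q\le\frac34Q\,\omega_M(\widehat T)$. If $q\ge2$, then $e_q\le2e_{q-1}\le12\,\omega_M(\widehat T)$. In both cases $\hat a\le Q\,\omega_M(\widehat T)$, so we have a new level.

\subsection{Proof of Theorem~\ref{t:D}}
\partn{1}
Iterating the construction gives levels indexed by $k\ge0$. By compactness there are $\tau_k\in\Pi'$ with $\tau_k=\vartheta_k(\tau_{k+1})$ for all~$k$. From now on, level~$k$ is evaluated at~$\tau_k$, and $f=f_{\tau_0}$. Since $f^{T_k}(0)=\sigma_k\tau_k\to0$, the orbit of~$0$ stays in~$\D_2$.

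Put $D_n=|(f^n)'(v)|$, so that $D_0=1$. We prove by induction that $\log D_n\ge\omega(n)+M$ for $n\ge1$. This gives $|Df^n(v)|\ge e^{\omega(n)}$ in the spherical metric as well. Let $T_k\le n<T_{k+1}$. Omitting the index~$k$, write $n=T+jS+i$, with $0\le j<q$ and $0\le i<S$. The points
$$y_l=f^{T+lS}(0)=\sigma H^{q-l}(p\,\tau_{k+1}),\qquad0\le l<q,$$
satisfy $|y_l|\asymp|\sigma|$. So \eqref{e:f'} and \eqref{e:level} give
$$D_T\asymp e^a,\qquad D_{T+lS}/D_{T+(l-1)S}\asymp e^b\quad\text{for }1\le l<q.$$

We claim that $D_n/D_{T+jS}=|(f^i)'(f(y_j))|\asymp D_i$. We may assume $i>0$, so that $k\ge1$ and $S=T_{k-1}$. Put $\chi=P\circ(\sigma_{k-1}^4E_{k-1})$. By~\eqref{e:level}, both $\chi$ and $f^i\circ\chi$ are univalent on~$\D_4$. The set $\chi(\D_2)$ contains $v=\chi(\tau_{k-1})$. It also contains $f(y_j)$, because $f(\sigma_kH_k(z))=\chi(p_{k-1}z)$. So the claim follows from the Koebe distortion theorem.

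By \eqref{e:geometry} and the induction hypothesis, for $M$ large we get
$$\log D_n\ge a+jb+\log D_i-O(j+1)\ge\omega(T)+j\omega(S)+\omega(i)+M\ge\omega(n)+M.$$

\partn{2}
By the one-quarter theorem, $E_k(\D_2)$ contains a disk about~$0$ of radius $\asymp|p_k|^4$. So there is $s_k\asymp|\sigma_{k+1}|$ with $f^{T_k}(\D_{s_k})\subset\D_{2|\sigma_k|}$, and these sets converge to~$0$. By~\eqref{e:geometry},
$$-\log|\sigma_{k+1}|=-\sum_{j\le k}\log|p_j|\le Q\sum_{j\le k}\omega_M(T_j).$$
Now $T_{j+2}\ge2T_j$, and $\omega(T)\le2\sum_{T/2<i\le T}\omega(i)/i$. Hence $\sum_{j\le k}\omega(T_j)\le4\Phi(T_k)$. It follows that $s_k\ge e^{-C\Phi(T_k)}$ for some~$C$.

\partn{3}
It remains to consider the case where $\omega(t)/t$ has a positive limit. Then $\Phi(n)$ is comparable to~$n$. With $H$ as in the initial level, let $\lambda\in\Pi'$ solve $H_\lambda(\lambda)=\lambda$. The critical value $v=\lambda$ is then a fixed point of $f=f_\lambda$ with $|f'(v)|\asymp A$. We take $A$ so large that $|f'(v)|\ge e^{\omega(1)}$, and put $T_k=k$ and $s_k=(2\sup_{\D_3}|f'|)^{-k}$. \qed

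\section{Mixing rates}\label{s:mixing}
In this section we prove Theorem~\ref{t:II}. Since $\Phi$ is a general sequence, we include the passage from tails to correlations. It is a standard renewal argument; compare~\cite{You,Gou,KKM}. We write $w_n=e^{c\Phi(n)}$, where $c>0$ will be decreased several times. This weight is increasing and submultiplicative, and it grows faster than any power of~$n$.

\subsection{Tail estimate}
We use the notation of Fact~\ref{f:inducing}. By Theorem~\ref{t:C} and the Koebe principle, each component~$W$ of~$D$ satisfies $\diam(W)\le Ce^{-c_0\Phi(m(W))}$ for some $c_0>0$. Also $\mu(W)\le C\diam(W)^{\HD(J(f))}$. So part~$2$ of the fact gives $\int_Vw_m^2\,d\mu<\infty$ for small~$c$. By bounded distortion and dominated convergence,
$$\int_V\prod_{i<k}w_{m\circ F^i}^2\,d\mu\le(1+\eps(c))^k\quad\text{for all $k\ge1$, where $\eps(c)\to0$ as $c\to0$.}$$
Write $G=F^\tau$. The time~$\tau$ has an exponential tail, because $F$ has bounded distortion and finitely many images. Applying the Cauchy--Schwarz inequality on each set $\{\tau=k\}$, we obtain for small~$c$
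\begin{equation}\label{e:tail}
\int_YR\,w_R\,d\mu<\infty.
\end{equation}

\subsection{Proof of part~$1$ of Theorem~\ref{t:II}}
Part~$3$ of Fact~\ref{f:inducing} provides the following. Modulo a null set, $Y$ has a countable partition~$\cP$ such that $R$ is constant on each $P\in\cP$ and $G:P\to Y$ is a bijection. The values of~$R$ have greatest common divisor~$1$. Give $Y$ the metric $\beta^{s(x,y)}$, where $s$ is the separation time and $\beta<1$ is close to~$1$, depending on~$\alpha$. Then the inverse branches of~$G$ contract by~$\beta$, and the logarithms of their Jacobians are uniformly Lipschitz. For $\psi$ H\"older of exponent~$\alpha$, the functions $\psi\circ f^j\circ(G|_P)^{-1}$, $0\le j<R(P)$, are uniformly Lipschitz too. Finally,
\begin{equation}\label{e:nu}
\nu=\sum_{P\in\cP}\sum_{0\le j<R(P)}f^j_*(\nu_Y|_P),
\end{equation}
where $\nu_Y$ is a measure on~$Y$ such that $\log(d\nu_Y/d\mu)$ is Lipschitz.

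\partn{1}
Let $\mu_0$ be the normalized restriction of~$\mu$ to~$Y$. Let $\cK_B$ be the set of probability measures~$\lambda$ on~$Y$ such that $\log(d\lambda/d\mu_0)$ is $B$-Lipschitz. If $B$ is large, there is $B'<B$ such that $G_*(\lambda|_P)/\lambda(P)\in\cK_{B'}$ for all $\lambda\in\cK_B$ and $P\in\cP$. So for a small $\xi>0$, independent of $\lambda$ and~$P$,
$$G_*(\lambda|_P)=\lambda(P)\bigl(\xi\mu_0+(1-\xi)\lambda_P\bigr),\qquad\text{with }\lambda_P\in\cK_B.$$
Repeat this splitting with each~$\lambda_P$, and so on, and group the terms by the total number of iterates of~$f$. We obtain $\lambda=\sum_{k\ge1}\lambda_k$, with $f^k_*\lambda_k=\|\lambda_k\|\mu_0$ and
\begin{equation}\label{e:moment}
\sum_k\|\lambda_k\|w_k\le\sum_{i\ge1}\xi(1-\xi)^{i-1}\Bigl(\sup_{\lambda'\in\cK_B}\int w_R\,d\lambda'\Bigr)^i\le C.
\end{equation}
The last inequality holds for small~$c$, since by~\eqref{e:tail} the supremum tends to~$1$ as $c\to0$.

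\partn{2}
Take $\lambda=\mu_0$, and put $p_k=\|\lambda_k\|$, $q_n=\sum_{k>n}p_k$ and $\mu_n=f^n_*\mu_0$. Then $\mu_n=\sum_{k=1}^np_k\mu_{n-k}+\sigma_n$, where $\sigma_n$ is a measure of mass~$q_n$. In terms of power series,
$$(1-z)\sum_n\mu_nz^n=\frac1{Q(z)}\sum_n\sigma_nz^n,\qquad Q(z)=\sum_nq_nz^n=\frac{1-\sum_kp_kz^k}{1-z}.$$
Since $p_k>0$ for each value~$k$ of~$R$, the function~$Q$ has no zero on~$\overline\D$. After decreasing~$c$, we have $\sum_nq_nw_n<\infty$, and $Q$ has no zero on the closed disk of radius $\lim_nw_n^{1/n}$.

This disk is the maximal ideal space of the convolution algebra $\{(x_n)_{n\ge0}:\sum|x_n|w_n<\infty\}$. By Gelfand's theorem, the coefficients of~$1/Q$ belong to this algebra. Hence $\sum_nw_n\|\mu_n-\mu_{n-1}\|<\infty$. The limit of~$\mu_n$ is invariant and absolutely continuous, so it equals~$\nu$, and $\|\mu_n-\nu\|\le C/w_n$. Together with~\eqref{e:moment}, this gives
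\begin{equation}\label{e:convergence}
\|f^n_*\lambda-\nu\|\le C/w_n\quad\text{for all }\lambda\in\cK_B.
\end{equation}

\partn{3}
Adding a constant to~$\psi$ does not change $\sC_n(\varphi,\psi)$. So we may assume that $\psi\ge1$ and that $\log\psi$ has H\"older constant at most~$1$. By~\eqref{e:nu}, the measure $\psi\nu$ is the sum of the measures $\lambda_{P,j}=f^j_*((\psi\circ f^j)\nu_Y|_P)$, each of mass at most $C\mu(P)$. If $B$ was chosen large enough, independently of~$\psi$, then $f_*^{R(P)-j}\lambda_{P,j}$ is a multiple of an element of~$\cK_B$. By~\eqref{e:convergence},
$$\bigl\|f^n_*\lambda_{P,j}-\|\lambda_{P,j}\|\nu\bigr\|\le C\mu(P)w_{R(P)}/w_n;$$
this is trivial when $n<R(P)$. Summing over $P$ and~$j$ and using~\eqref{e:tail}, we get $|\sC_n(\varphi,\psi)|\le C\|\varphi\|_\infty/w_n$. \qed

\subsection{Proof of part~$2$ of Theorem~\ref{t:II}}
Let $f$, $T_k$ and $s_k$ be given by Theorem~\ref{t:D}. Since $\nu$ has no atoms, there is a set~$X$ with $\nu(X)>0$ that is disjoint from $f^{T_k}(\D_{s_k})$ for all large~$k$. Let $\varphi$ be its indicator function. Put $\psi_k(z)=\max\{0,s_k-|z|\}$; these functions have bounded Lipschitz norms.

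By~\eqref{e:nu}, the density of~$\nu$ is bounded below on the neighborhood~$Y$ of~$0$. By~\cite[Theorem~1]{LS08}, see also~\cite[\S1]{RS}, for each $\eps>0$ and all small~$\delta$ we have $\mu(B(0,\delta))\ge\delta^{\HD(J(f))+\eps}$. Hence, for large~$k$,
$$|\sC_{T_k}(\varphi,\psi_k)|=\nu(X)\int\psi_k\,d\nu\ge s_k^4\ge e^{-4C\Phi(T_k)}.$$
So the linear functionals $\psi\mapsto e^{5C\Phi(n)}\sC_n(\varphi,\psi)$ on the space of Lipschitz functions have unbounded norms. By the uniform boundedness principle, they are unbounded at some~$\psi$. \qed

\end{document}
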